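\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}\ }
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\tG}{\widetilde G}

\title{Half-integral coarse Erd\H{o}s-P\'osa and grid theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a family of subgraphs \emph{$r$-half-integral} if every ball of radius $r$
meets at most two of its members. We prove that every graph either has an
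$r$-half-integral family of $k$ odd cycles or can be made bipartite by deleting
$\mathcal O_k(1)$ balls of radius $\mathcal O_k(r)$. This extends Reed's
half-integral Erd\H{o}s-P\'osa theorem to every scale.

We also prove that every graph either has an $r$-half-integral family of $t$
pairwise intersecting connected subgraphs or has a tree-decomposition whose bags
are covered by $\mathcal O_t(1)$ balls of radius $\mathcal O_t(r)$. Thus the
conjectured coarse grid theorem, which is false, becomes true half-integrally.
This characterises the classes that are quasi-isometric to graphs of bounded
tree-width. Neither theorem makes any assumption on the graph.
\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s and P\'osa~\cite{EP} showed that a graph without many disjoint cycles
has a small feedback vertex set. Ahn, Gollin, Huynh, and Kwon~\cite{AGHK} gave
this duality a metric form, in which the cycles are pairwise non-adjacent and the
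deleted vertices become balls. Results of this kind are now known for cycles at
any prescribed distance~\cite{DJMM,CDJKMMS}, for $S$-cycles~\cite{AK}, for even
cycles~\cite{AJKLP}, for fat cycles~\cite{ABBD}, and for induced packings of
planar minors~\cite{CRT}.

Much of the classical theory rests on Menger's theorem and the grid theorem, and
the coarse versions of both are false. Nguyen, Scott, and Seymour~\cite{NSS4}
found graphs in which two sets are neither joined by three paths pairwise at
distance at least three nor separated by a bounded number of bounded balls. Such
graphs exist even with bounded degree~\cite{DGHHLSWY}. Albrechtsen and
Davies~\cite{AD} disproved the conjecture of Georgakopoulos and
Papasoglu~\cite{GP} that graphs with no large fat grid minor are quasi-isometric
to graphs of bounded tree-width. There are positive results for restricted hosts,
such as Korhonen's induced grid theorem for bounded degree~\cite{Korhonen} and
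the coarse Menger theorems for surfaces~\cite{BPP} and proper minor-closed
classes~\cite{LiuMenger}.

When an integral duality fails, one usually asks for a half-integral one. Odd
cycles are the standard example: they do not have the Erd\H{o}s-P\'osa property,
but Reed~\cite{Reed} proved the duality when each vertex may be used twice. We
show that the same relaxation works at every scale and in every graph.

Write $B_G(X,r)$ for the set of vertices at distance at most $r$ from $X$. A
family of subgraphs of $G$ is \emph{$r$-half-integral} if every ball $B_G(v,r)$
meets at most two of its members. Our first main result is a coarse form of
Reed's theorem.

\begin{theorem}\label{thm:odd}
There is a function $f_1$ such that for all positive integers $k$ and $r$, every
graph $G$ has either an $r$-half-integral family of $k$ odd cycles or a set $X$
of at most $f_1(k)$ vertices such that $G-B_G(X,f_1(k)r)$ is bipartite.
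\end{theorem}

The number of balls does not depend on $r$. Subdividing every edge a large even
number of times recovers Reed's theorem. The same operation on Escher
walls~\cite{Reed} shows that ``at most two'' cannot be improved to ``at most
one''.

Our second main result replaces the coarse grid conjecture.

\begin{theorem}\label{thm:grid}
There is a function $f_2$ such that for all positive integers $t$ and $r$, every
graph has either an $r$-half-integral family of $t$ pairwise intersecting
connected subgraphs or a tree-decomposition in which every bag is covered by at
most $f_2(t)$ balls of radius $f_2(t)r$.
\end{theorem}

Here is the relation to fat minors. An \emph{$r$-half-integral model} of a graph
$H$ consists of a connected subgraph $F_v$ for each $v\in V(H)$ and a path from
$F_u$ to $F_v$ for each $uv\in E(H)$, which together form an $r$-half-integral
family. In a $(2r+1)$-fat model, a ball of radius $r$ also meets at most two
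parts, but these two must come from a vertex and an incident edge. We only drop
this incidence requirement. For $t=|V(H)|+|E(H)|$, the first outcome of
Theorem~\ref{thm:grid} gives an $r$-half-integral model of $H$, by using one
member for each vertex and one for each edge. In particular, $H$ may be any grid.

Theorem~\ref{thm:grid} has a converse, which gives the following
characterisation.

\begin{corollary}\label{cor:qi}
A class of graphs is uniformly quasi-isometric to graphs of bounded tree-width if
and only if, for some $t$ and $r$, no graph in the class has an $r$-half-integral
family of $t$ pairwise intersecting connected subgraphs.
\end{corollary}

Both proofs use the following Menger-type theorem, which we prove first.

\begin{theorem}\label{thm:menger}
There is a function $f_3$ such that for all positive integers $k$ and $r$, every
graph $G$, and all $A,Z\subseteq V(G)$, there is either an $r$-half-integral
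family of $k$ paths from $A$ to $Z$ or a set $X$ of at most $f_3(k)$ vertices
such that $B_G(X,f_3(k)r)$ meets every such path.
\end{theorem}

We outline the proofs. For Theorem~\ref{thm:menger} we choose the paths one at a
time. The places where later paths may approach earlier ones are contracted to
far-apart vertices, called gates, each of which may be used once. The difficulty
is to choose the next path so that its gates can be spared. Connectivity with
respect to balls is not submodular, so we certify it by the ordinary connectivity
of a bounded number of auxiliary graphs. We then claim gates greedily, always
beyond the last minimum separator of each auxiliary graph.

For Theorem~\ref{thm:grid}, a large half-integral family of paths contains either
many pairwise close paths, which give the first outcome, or many pairwise far
paths. In the latter case we adapt an argument of Reed and Wood~\cite{RW}. For
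Theorem~\ref{thm:odd} we find many pairwise intersecting subgraphs with bipartite
union, and many paths that break its parity. A ball may meet six of these
objects. Three applications of fractional stable matchings reduce six to two.

Section~\ref{sec:prelim} lists the results that we use. Section~\ref{sec:gates}
treats gates. Sections~\ref{sec:menger}, \ref{sec:grid}, and~\ref{sec:odd} prove
Theorems~\ref{thm:menger}, \ref{thm:grid}, and~\ref{thm:odd}, and
Section~\ref{sec:discussion} contains open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, and $[n]=\{1,\dots,n\}$. Distances and balls without a
subscript are taken in $G$. Families are indexed, so a repeated member is counted
with multiplicity. We also use the term $r$-half-integral for families of walks.
An \emph{$(A,Z)$-path} or \emph{$(A,Z)$-walk} starts in $A$ and ends in $Z$; it
may be a single vertex. A set is \emph{$R$-scattered} if its vertices are
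pairwise at distance more than $R$.

A \emph{network} is a graph with positive integer weights on its vertices, a set
of sources, and a set of sinks. A \emph{separator} is a vertex set meeting every
path from a source to a sink. By Menger's theorem, if every separator has weight
at least $\tau$, then there are $\tau$ such paths which use each vertex at most
as often as its weight. The next fact is standard.

\begin{lemma}\label{lem:last}
Every network has a minimum-weight separator $C^*$ which meets every path from
any minimum-weight separator to a sink.
\end{lemma}

\begin{proof}
For a set $W$ containing no source, let $\partial W$ consist of the vertices
outside $W$ that are sinks or have a neighbour in $W$. It meets every path from
outside $W$ to a sink, so it is a separator. Its weight is a submodular function
of $W$, so there is a least minimiser $W^*$. Let $C^*=\partial W^*$. If $C$ is a
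minimum-weight separator and $W$ is the set of vertices that can reach a sink
avoiding $C$, then $\partial W\subseteq C$. Hence $W^*\subseteq W$, and $C$ lies
outside $W^*$.
\end{proof}

We need the existence of fractional stable matchings, which goes back to
Tan~\cite{Tan}. The form below follows from the hypergraph version of Aharoni and
Fleiner by adding a private vertex to every edge.

\begin{theorem}[Aharoni and Fleiner~\cite{AF}]\label{thm:stable}
Suppose that each vertex $v$ of a loopless multigraph has a linear order $\le_v$
on its incident edges. Then there are non-negative edge weights $x$, with sum at
most $1$ at each vertex, such that every edge $e$ has an end $v$ with
$\sum_{e'\le_v e}x(e')=1$.
\end{theorem}

\begin{theorem}[Mader~\cite{Mader}]\label{thm:mader}
An $n$-vertex graph with no $K_t$ minor has at most $2^tn$ edges.
\end{theorem}

Given non-negative weights on $V(G)$, a set $Y$ is a \emph{balanced separator} if
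every component of $G-Y$ has at most half of the total weight.

\begin{theorem}[Abrishami et al.~\cite{ACKPPR}]\label{thm:sep}
Suppose that every non-negative weighting of $V(G)$ has a balanced separator
covered by $n$ balls of radius $R$. Then $G$ has a tree-decomposition in which
every bag is covered by $\mathcal O(n^2\log n)$ balls of radius
$\mathcal O(Rn^2\log n)$.
\end{theorem}

\section{Robust sets and gates}\label{sec:gates}

In this section and the next, $G$ is an arbitrary graph with sets
$A,Z,S\subseteq V(G)$. The vertices of $S$ are the \emph{gates}. No constant
depends on these data.

A set $U\subseteq V(G)$ is \emph{$(n,R)$-robust} if $G[U\setminus B(X,R)]$
contains an $(A,Z)$-path for every $X\subseteq V(G)$ with $|X|\le n$. Let
$D(U,\rho)$ be the set of last vertices of the paths of length at most $\rho$
that start in $U$ and contain no gate except possibly their last vertex. Thus
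\[
U\subseteq D(U,\rho)\subseteq B(U,\rho)
\qquad\text{and}\qquad
D(D(U,\rho),\rho')\subseteq D(U,\rho+\rho').
\]

The first lemma finds several families of walks. They may be crowded together
only inside certain sets $T_i$, one for each family, and these sets are far
apart.

\begin{lemma}\label{lem:strata}
For every positive integer $g$ there are positive integers $m$ and $c$ such that
the following holds with $N=g^2m$. Let $\lambda$ be a positive integer, let $S$
be $c\lambda$-scattered, and let $U$ be $(N,c\lambda)$-robust. Then for each
$i\in[g]$ there are a set $T_i$ and a family $\cL_i$ of $N$ $(A,Z)$-walks, all
contained in $D(U,c\lambda)$. Each walk of $\cL_i$ is divided into single
vertices of $T_i$ and subwalks called \emph{pieces}, so that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the sets $S,T_1,\dots,T_g$ are pairwise at distance more than $\lambda$;
\item each piece contains at most one gate and is at distance more than $\lambda$
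from all other gates, and each gate lies in at most one piece of $\cL_i$;
\item every ball of radius $\lambda$ meets at most $m$ pieces of $\cL_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=73g^3$ and $m=73gq$, so that $N=q^2$. Put
\[
c=(g+2)50^g,\qquad \sigma_h=50^h\lambda,\qquad \rho_i=(g-i)\sigma_g,\qquad T_0=S.
\]
For $i=1,\dots,g$ we define in turn a family $\cK_i$ of balls, the set
$O_i=D(U,\rho_i)\setminus\bigcup\cK_i$, and the family $\cL_i$. The set $T_i$
consists of the vertices of $O_i$ on walks of $\cL_i$. We maintain the following
property.
\begin{equation}\label{eq:geo}
\text{A walk of $\cL_i$ that meets a component $C$ of $G[O_i]$ does so in a
shortest path of $C$.}
\end{equation}

\step{The balls}
Put $B(s,\sigma_i)$ into $\cK_i$ for every gate $s$. Now let $1\le j<i$ and
$\sigma=\sigma_{i-j}$. Call $y\in T_j$ \emph{safe} if
$B(y,30\sigma)\subseteq O_j$, and \emph{crowded} if $B(y,5\sigma)$ meets more
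than $q$ walks of $\cL_j$. Add to $\cK_i$
\begin{itemize}
\item the balls of radius $2\sigma$ around a maximal $\sigma$-scattered set of
safe uncrowded vertices;
\item the balls of radius $12\sigma$ around a maximal $11\sigma$-scattered set of
safe crowded vertices.
\end{itemize}
They cover every vertex within distance $\sigma$ of a safe vertex of $T_j$. All
balls of $\cK_i$ have radius at most $\sigma_g$.

\begin{claim}\label{clm:cover}
The set $O_i$ is at distance more than $\lambda$ from $T_0\cup\dots\cup T_{i-1}$.
\end{claim}

\begin{proof}
Suppose that $x\in O_i$ violates this. Take the least $j<i$ with
$\dist(x,T_j)\le\sigma_{i-j}$, and a vertex $y\in T_j$ closest to $x$. As $x$ is
not covered by $\cK_i$, we have $j\ge1$ and $y$ is not safe. Hence
$B(x,31\sigma_{i-j})\not\subseteq O_j$. Since
$\dist(x,S)>\sigma_i\ge31\sigma_{i-j}$, this ball lies in
$D(U,\rho_i+\sigma_g)\subseteq D(U,\rho_j)$. So it meets a ball of $\cK_j$,
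centred in some $T_{j'}$ with $j'<j$. Then
\[
\dist(x,T_{j'})\le 31\sigma_{i-j}+12\sigma_{j-j'}\le\sigma_{i-j'},
\]
contrary to the choice of $j$.
\end{proof}

\begin{claim}\label{clm:mult}
Every ball of radius $\lambda$ meets at most $m$ balls of $\cK_i$.
\end{claim}

\begin{proof}
It meets at most one ball centred at a gate. Fix $1\le j<i$ and
$\sigma=\sigma_{i-j}$, and consider the balls centred in $T_j$ that it meets.

The uncrowded centres all lie in $B(y,5\sigma)$, where $y$ is any one of them.
Hence they lie on at most $q$ walks of $\cL_j$. As $y$ is safe, \eqref{eq:geo}
shows that the centres on one walk lie on a path of length at most $10\sigma$. So
there are at most $11q$ uncrowded centres.

The balls of radius $5\sigma$ around the crowded centres are pairwise at distance
more than $\sigma$. They all lie in $B(y,30\sigma)$, where $y$ is any one of
these centres. By~\eqref{eq:geo}, each of the $q^2$ walks of $\cL_j$ meets at
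most $61$ of them, while each of them meets more than $q$ walks. So there are at
most $61q$ crowded centres. Summing over $j$ gives at most $1+72gq\le m$ balls.
\end{proof}

\step{The walks}
Form a graph whose vertices are the sets $\{o\}$ with $o\in O_i$ and the sets
$K\cap U$ with $K\in\cK_i$. Two sets are adjacent if an edge of $G$ joins them.
By robustness, deleting at most $N$ vertices of the second kind leaves a path
from a set meeting $A$ to a set meeting $Z$. By Menger's theorem there are $N$
such paths, no two of which share a vertex of the second kind.

Turn these paths into $(A,Z)$-walks in $G$. A visit to $K\cap U$ becomes a piece,
which follows a shortest path from a vertex of $K\cap U$ to the centre of $K$ and
then a shortest path to a vertex of $K\cap U$. Thus there are $N$ $(A,Z)$-walks
made of such pieces and of vertices of $O_i$, with at most one piece for each
ball. Let $\cL_i$ be such a family with the fewest pieces and, subject to this,
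of least total length. Then~\eqref{eq:geo} holds, since the part of a walk
between two visits to $C$ can be replaced by a shortest path of $C$.

Claims~\ref{clm:cover} and~\ref{clm:mult} give (a) and (c). A piece in
$B(s,\sigma_i)$ contains $s$ and is at distance more than $\lambda$ from the
other gates. Every other piece lies within $12\sigma$ of a safe vertex, for the
relevant $\sigma$. It is therefore at distance more than $18\sigma$ from $S$, as
no $O_j$ contains a gate. This gives (b), and also shows that all pieces lie in
$D(U,\sigma_g)$.
\end{proof}

The next lemma is the central step. It finds a path whose gates can be spared.
Note that $M$ does not depend on $\lambda$.

\begin{lemma}\label{lem:spare}
For every positive integer $n$ there are positive integers $M$, $N$, and $c$ such
that the following holds. Let $\lambda$ be a positive integer, let $S$ be
$c\lambda$-scattered, and let $U$ be $(N,c\lambda)$-robust. Then there are a set
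$S_0\subseteq S$ and $(A,Z)$-paths $P_0,Q_1,\dots,Q_M$ in $D(U,c\lambda)$ such
that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every gate on $P_0$ is in $S_0$;
\item every $Q_a$ is at distance more than $\lambda$ from $S_0$;
\item for every set $X$ of at most $n$ vertices, some $Q_a$ avoids
$B(X,\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=3n(n+1)$, and let $m$, $N$, and $c_1$ be the constants of
Lemma~\ref{lem:strata}. Put
\[
w=gm,\qquad \tau=2nw+1,\qquad M=(n+1)\tau,\qquad c=(c_1+1)(6n+2).
\]
Apply Lemma~\ref{lem:strata} with $(6n+2)\lambda$ in place of $\lambda$, and let
$T=T_1\cup\dots\cup T_g$.

For each $h\in\{0,\dots,n\}$ we define a network $\Gamma_h$. Each vertex has a
\emph{body}, a connected subset of $D(U,c\lambda)$. The vertices are
\begin{itemize}
\item the components of $G[B(T,3h\lambda)]$, of weight $w$, each being its own
body;
\item the pieces containing no gate, of weight $1$, each being its own body;
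\item the gates that lie in a piece, of weight $1$, the body of a gate being the
union of the pieces containing it.
\end{itemize}
Each of the $gN$ walks determines a sequence of vertices of $\Gamma_h$. Make
consecutive distinct vertices adjacent, the first vertex a source, and the last
vertex a sink. The bodies along a path from a source to a sink contain an
$(A,Z)$-path of $G$.

By (a), each component above meets only one $T_i$, so it is used by at most
$N=gw$ walks. By (b), a gate is used by at most $g$ walks. Thus a vertex of
weight $x$ is used by at most $gx$ of the $g^2w$ walks. As $(n+1)\tau<gw$, we
obtain the following.
\begin{equation}\label{eq:avoid}
\text{Given a set of weight at most $\tau$ in each $\Gamma_h$, some walk avoids
all $n+1$ sets.}
\end{equation}

Choose a maximal set $S_0\subseteq S$ such that
\begin{enumerate}[label=(\arabic*)]
\item for every $h$, every separator of $\Gamma_h-S_0$ has weight at least
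$\tau$;
\item every $s\in S_0$ can be reached from $A$ by a path in $D(U,c\lambda)$ all
of whose gates are in $S_0$.
\end{enumerate}
The empty set qualifies by~\eqref{eq:avoid}.

\step{The path $P_0$}
If $\Gamma_h-S_0$ has a separator of weight $\tau$, let $C_h$ be the separator
given by Lemma~\ref{lem:last}. Otherwise let $C_h=\emptyset$.
By~\eqref{eq:avoid}, some walk $L$ avoids $C_h$ in $\Gamma_h$ for every $h$. Let
$L'$ be the part of $L$ after its last piece containing a gate of $S_0$, or all
of $L$ if there is no such piece.

Suppose that $L'$ contains a gate, and let $s$ be the first one. Then
$s\notin S_0$, and $S_0\cup\{s\}$ satisfies (2). For every $h$, the rest of $L'$
leads from $s$ to a sink of $\Gamma_h-S_0$ and avoids $C_h$. So $s$ lies in no
separator of weight $\tau$ of this network. Since $s$ has weight $1$, the set
$S_0\cup\{s\}$ satisfies (1), contrary to maximality. Hence $L'$ contains no
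gate, and together with (2) this gives $P_0$.

\step{The paths $Q_a$}
By (1), each $\Gamma_h-S_0$ has $\tau$ paths from sources to sinks that respect
the weights. Choose an $(A,Z)$-path in the bodies along each of them. This gives
$Q_1,\dots,Q_M$, and (ii) follows from (a) and (b).

Let $|X|\le n$. For each $x\in X$, at most one $h$ satisfies
$|\dist(x,T)-3h\lambda|\le\lambda$. Fix an $h$ which satisfies this for no
$x\in X$. Then each ball $B(x,\lambda)$ is contained in $B(T,3h\lambda)$ or
disjoint from it, so it meets at most one body of weight $w$. By (c), it meets at
most $gm=w$ bodies of weight $1$. Hence $B(X,\lambda)$ meets at most $2nw<\tau$
of the paths obtained from $\Gamma_h$. This proves (iii).
\end{proof}

\section{A proof of Theorem~\ref{thm:menger}}\label{sec:menger}

Theorem~\ref{thm:menger} is the case $S=\emptyset$ and $U=V(G)$ of the next
proposition. Rerouting along a shortest path also underlies the two-path theorem
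of~\cite{AHJKW,GP}, and the contraction of far-apart balls was used by
Korhonen~\cite{Korhonen}.

\begin{proposition}\label{prop:menger}
For every positive integer $k$ there are positive integers $N$ and $c$ such that
the following holds for every positive integer $r$. If $S$ is $cr$-scattered and
$U$ is $(N,cr)$-robust, then $D(U,cr)$ contains an $r$-half-integral family of
$k$ $(A,Z)$-paths, no two of which share a gate.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=1$ take $N=c=1$. Let $N'$ and $c'$ be the
constants for $k-1$, and let $M$, $N$, and $c_0$ be given by
Lemma~\ref{lem:spare} for $n=N'$. Put
\[
\rho=(c'+3)r,\qquad \ell=50(2M+1)\rho,\qquad \lambda=20\ell,\qquad
c=(c_0+1)\lambda/r.
\]
Then $c$ does not depend on $r$. Take $S_0,P_0,Q_1,\dots,Q_M$ from
Lemma~\ref{lem:spare}, and let $U_1=\bigcup_aV(Q_a)$. We have
$D(U_1,\lambda)\subseteq D(U,cr)$ and $\dist(U_1,S_0)>\lambda$. Let $P$ be a
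shortest $(A,Z)$-path in the subgraph induced by
$D(U,cr)\setminus(S\setminus S_0)$. It exists because of $P_0$, and it will be
one of our $k$ paths.

\step{Rerouting along $P$}
Divide $P$ into consecutive disjoint subpaths, called \emph{blocks}, with $\ell$
vertices each; the last one may have fewer. A vertex $x$ is \emph{close} to a
block $b$ if $\dist(x,b)\le\rho<\dist(x,S)$.

Traverse $Q_a$. On reaching a vertex $x$ close to a block $b$, let $y$ be the
last vertex of $Q_a$ close to $b$; possibly $y=x$. Replace $xQ_ay$ by a shortest
path from $x$ to $b$, a subpath of $b$, and a shortest path from $b$ to $y$. Call
this subpath of $b$ a \emph{run} and its ends \emph{feet}. Resume after $y$. Each
block is used at most once, and the resulting walk $Q_a'$ lies in
$D(V(Q_a),\rho+\ell)$. Every vertex of $Q'_a$
\begin{itemize}
\item lies on a run, or
\item is within distance $\rho$ of a foot or of a gate in $S\setminus S_0$, or
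\item lies on $Q_a$ and is at distance more than $\rho$ from $P$.
\end{itemize}

Each block contains at most $2M$ feet. So each block with $\ell$ vertices has a
subpath of length $45\rho$ without feet. Fix one, and call its middle subpath of
length $5\rho$ a \emph{gap}. Deleting the internal vertices of the gaps divides
$P$ into \emph{segments}, each of length less than $2\ell$. A segment is
\emph{used} if it contains a foot, and a gap is \emph{used} if it lies in a run.
The two segments next to a used gap are used.

A vertex $u$ of a used segment or gap lies in $D(U_1,\rho+2\ell)$, because all
gates of $P$ are in $S_0$. If $\dist(u,S)>15\rho$, then $B(u,15\rho)$ lies in
$D(U,cr)\setminus S$. The choice of $P$ then gives
\begin{equation}\label{eq:straight}
\dist_P(u,v)=\dist(u,v)\quad\text{for all }v\in V(P)\cap B(u,15\rho).
\end{equation}

\step{Cells and links}
For each gate $s\in S\setminus S_0$ we define a \emph{cell}. It consists of
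$B(s,\rho)$ and, for every used segment $I$ with $\dist(I,s)\le20\rho$, of
$B(I,\rho)$ and a shortest path from $I$ to $s$. For every other used segment
$I$, the set $B(I,\rho)$ is a cell on its own. Each cell induces a connected
subgraph of diameter at most $5\ell$ and contains at most one gate. A \emph{link}
is a used gap whose ends lie in different cells.

\begin{claim}\label{clm:cells}
Distinct cells are at distance more than $\rho$. A link is at distance more than
$\rho$ from every other link, and from every cell containing neither of its ends.
\end{claim}

\begin{proof}
The cells of two gates are far apart because $S$ is $cr$-scattered. Now let $I$
be a used segment with $\dist(I,S)>20\rho$. By~\eqref{eq:straight}, every other
segment $I'$ is at distance at least $5\rho$ from $I$. So it remains to consider
a vertex $z$ on a shortest path, of length at most $20\rho$, from $I'$ to a gate
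$s$. If $\dist(z,I)\le2\rho$, then $\dist(z,s)>18\rho$. This gives
$\dist(z,I')<2\rho$ and $\dist(I,I')<4\rho$, a contradiction.

Let $J$ be a link. The two segments next to $J$ cannot belong to the cells of two
different gates. So one of them is at distance more than $20\rho$ from $S$, and
$\dist(J,S)>15\rho$. By~\eqref{eq:straight}, $J$ is at distance more than
$15\rho$ from every other gap, and from every segment $I'$ that is not next to
$J$. Finally, let $z$ lie on a path from such an $I'$ to a gate $s$, as above. If
$\dist(z,J)\le\rho$, then $\dist(z,s)>14\rho$. This gives $\dist(z,I')<6\rho$ and
$\dist(J,I')<7\rho$, a contradiction.
\end{proof}

\step{The inductive call}
Let $G'$ be obtained from $G$ by contracting every cell and then adding, for
every link, a new path of length $5\rho$ between its two cells. The gates of $G'$
are the contracted cells. By Claim~\ref{clm:cells} they form a $\rho$-scattered
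set. Call a vertex of $G'$ \emph{ordinary} if it is a vertex of $G$ outside all
cells.

Each $Q_a'$ gives a walk $Q_a''$ in $G'$. When a run passes through a link, we
use the new path instead. When it passes through another gap, we stay at the cell
containing both ends. Let $U'=\bigcup_aV(Q''_a)$, and let $A'$ and $Z'$ be the
sets of first and last vertices of these walks. Every ordinary vertex of $U'$
lies in $U_1$ and is at distance more than $\rho$ from $P$.

Define $\varphi\colon V(G')\to V(G)$ by fixing ordinary vertices, sending each
gate into its cell, and sending each new path onto its link. A path of length at
most $\rho$ in $G'$ contains at most one gate, so the images of its ends are
within distance $\rho+5\ell$. The image of each vertex of $Q''_a$ is within
distance $\rho+6\ell$ of $Q_a$. Hence, if $Q''_a$ meets $B_{G'}(x,c'r)$, then
$Q_a$ meets $B(\varphi(x),\lambda)$. By Lemma~\ref{lem:spare}(iii), $U'$ is
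$(N',c'r)$-robust in $G'$.

Let $P'_1,\dots,P'_{k-1}$ be the $(A',Z')$-paths given by induction. They lie in
the set $D(U',c'r)$ defined in $G'$. So each of their ordinary vertices is joined
to $U'$ by a path of length at most $c'r$ consisting of ordinary vertices. It
therefore lies in $D(U_1,c'r)$ and is at distance more than $2r$ from $P$.

A path $P'_a$ which enters a new path traverses all of it. Replace such new paths
by their links, and replace each gate by a shortest path inside its cell between
the appropriate vertices. If $P'_a$ starts or ends at a gate, use a vertex of
$A\cap U_1$ or $Z\cap U_1$ there. The resulting walk contains an $(A,Z)$-path
$P_a$. Each path inside a cell has length at most $5\ell$, contains at most one
gate, and has both ends in $D(U_1,\rho+\ell)$. Hence $P_a$ lies in
$D(U_1,\lambda)$ and avoids $S_0$. As no cell is used twice, no two of
$P,P_1,\dots,P_{k-1}$ share a gate.

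Consider a ball of radius $r$ in $G$. Suppose that it meets $P$. Then it can meet
$P_a$ only in a cell or link used by $P'_a$. If it met both $P_a$ and $P_b$, then
$P'_a$ and $P'_b$ would share a gate by Claim~\ref{clm:cells}. So it meets at
most one $P_a$. Suppose instead that it avoids $P$. Then it avoids all links. Its
image under the contraction lies in a ball of radius $r$ in $G'$, and meets
$P'_a$ whenever the ball meets $P_a$. So it meets at most two of the paths.
\end{proof}

\section{A proof of Theorem~\ref{thm:grid}}\label{sec:grid}

A \emph{$(\theta,R)$-haven} in $G$ assigns to each set $X$ of at most $\theta$
vertices the vertex set $\beta(X)$ of a component of $G-B(X,R)$, so that
$\beta(X')\subseteq\beta(X)$ whenever $X\subseteq X'$. For $\rho\le R$, let
$\beta_\rho(X)$ be the vertex set of the component of $G-B(X,\rho)$ containing
$\beta(X)$. This set shrinks as $X$ and $\rho$ grow, and
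\begin{equation}\label{eq:haven}
B(\beta_{\rho+\delta}(X),\delta)\subseteq\beta_\rho(X).
\end{equation}
A subgraph is \emph{$(n,\rho)$-large} if it meets $\beta_\rho(X)$ whenever
$|X|\le n$. The largeness in the next proposition is needed only for odd cycles.
The last step of its proof follows Reed and Wood~\cite{RW}.

\begin{proposition}\label{prop:bramble}
For all positive integers $t$ and $n$ there are $\theta$ and $c$ such that the
following holds for every positive integer $r$. Every graph with a
$(\theta,cr)$-haven has an $r$-half-integral family of $t$ pairwise intersecting
connected subgraphs, each of which is $(n,r)$-large.
\end{proposition}

\begin{proof}
Let $K_0=2^{t+1}t^4$. By Ramsey's theorem, choose $K$ so that every graph on $K$
vertices has a clique of size $t$ or an independent set of size $K_0$. Let $N$
and $c_1$ be given by Proposition~\ref{prop:menger} for $K$ paths. Put
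\[
n_1=t^2n+N,\qquad \rho=(3c_1+3)r,\qquad \theta=t(n_1+1),\qquad c=3c_1+5.
\]

We first find connected $(n_1,\rho)$-large subgraphs $H_1,\dots,H_t$ that are
pairwise at distance more than $2r$. Let $X_0=\emptyset$. Given $X_{i-1}$ of size
at most $(i-1)(n_1+1)$, the set $\beta_{\rho+2r}(X_{i-1})$ induces a connected
$(n_1,\rho)$-large subgraph. Let $H_i$ be a minimal connected $(n_1,\rho)$-large
induced subgraph of it. Choose $v$ so that $H_i-v$ is connected or empty. Then
$H_i-v$ avoids $\beta_\rho(X)$ for some $X$ with $|X|\le n_1$. Let
$X_i=X_{i-1}\cup X\cup\{v\}$. Now $H_i$ avoids $\beta_\rho(X_i)$, so
by~\eqref{eq:haven} it is at distance more than $2r$ from all later subgraphs.

Start with $Y=\emptyset$ and go through the pairs $i<j$. If $\beta_{3r}(Y)$
contains a path from $H_i$ to $H_j$ that is not $(n,r)$-large, call it $P_{ij}$,
and add to $Y$ a set of at most $n$ vertices witnessing this. Otherwise call the
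pair \emph{open}. In the end $|Y|\le t^2n$. By~\eqref{eq:haven}, the chosen paths
are at distance more than $2r$ from each other and from $\beta_{3r}(Y)$.

Let $ij$ be open. For $|X|\le N$, the connected set $\beta_\rho(X\cup Y)$ meets
both $H_i$ and $H_j$. So $\beta_\rho(Y)$ is $(N,3c_1r)$-robust for $A=V(H_i)$ and
$Z=V(H_j)$. Proposition~\ref{prop:menger}, with no gates, gives a
$3r$-half-integral family of $K$ paths from $H_i$ to $H_j$. They lie in
$\beta_{3r}(Y)$ by~\eqref{eq:haven}, and so they are $(n,r)$-large. If $t$ of
them are pairwise at distance at most $4r$, then their $2r$-neighbourhoods form
the required family. So we may assume that there is a family $\cL_{ij}$ of $K_0$
of them that are pairwise at distance more than $4r$.

For distinct open pairs $e$ and $e'$, consider the bipartite graph with sides
$\cL_e$ and $\cL_{e'}$ in which paths at distance at most $2r$ are adjacent.
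Suppose that it has a $K_t$ minor. For each branch set, take the union of the
$r$-neighbourhoods of its paths. These $t$ sets are connected and pairwise
intersect. A ball of radius $r$ meets at most one neighbourhood from each side,
so we are done.

Otherwise, by Theorem~\ref{thm:mader}, each of these bipartite graphs has at most
$2^{t+1}K_0$ edges. Choose $P_e\in\cL_e$ uniformly and independently for all open
$e$. Two given choices are at distance at most $2r$ with probability at most
$t^{-4}$. So for some choice all the paths $P_{ij}$ are pairwise at distance more
than $2r$. Let $F_i=H_i\cup\bigcup_{j>i}P_{ij}$. These subgraphs are connected,
pairwise intersecting, and $(n,r)$-large. A ball of radius $r$ meets at most one
$H_i$ and at most one $P_{ij}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Take $\theta$ and $c$ from Proposition~\ref{prop:bramble} with $n=1$. By
Theorem~\ref{thm:sep}, we may assume that some weighting has no balanced
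separator covered by $\theta$ balls of radius $cr$. For $|X|\le\theta$, let
$\beta(X)$ be the component of $G-B(X,cr)$ with more than half of the weight.
This is a $(\theta,cr)$-haven, so Proposition~\ref{prop:bramble} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
By Nguyen, Scott, and Seymour~\cite{NSS1} and Hickingbotham~\cite{Hick}, a class
is uniformly quasi-isometric to graphs of bounded tree-width exactly when, for
some $n$ and $R$, all its members have tree-decompositions with bags covered by
$n$ balls of radius $R$. Theorem~\ref{thm:grid} gives one direction. For the
other, the Helly property of subtrees shows that some bag meets every member of a
family of pairwise intersecting connected subgraphs. If the family is
$R$-half-integral, then it has at most $2n$ members.
\end{proof}

\section{A proof of Theorem~\ref{thm:odd}}\label{sec:odd}

As in Reed's proof~\cite{Reed}, we begin by locating the odd cycles.

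\begin{lemma}\label{lem:oddhaven}
Let $k,\theta,R,r$ be positive integers and let $U\subseteq V(G)$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G[U]$ has $k$ odd cycles that are pairwise at distance more than $2r$ in
$G$, or
\item $G[U\setminus B(X,R+2r)]$ is bipartite for some $X$ with
$|X|\le(2^{k-1}-1)\theta$, or
\item $G$ has a $(\theta,R)$-haven $\beta$ such that no $G[\beta(X)]$ is
bipartite.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$; the case $k=1$ is clear. For $|X|\le\theta$, let
$U_X=U\setminus B(X,R+2r)$. We may assume that every $G[U_X]$ has an odd cycle.
If for every $X$ these cycles lie in a single component $\beta(X)$ of $G-B(X,R)$,
then (iii) holds.

Otherwise some $U_X$ splits into two sets at distance more than $2r$, each
containing an odd cycle. Apply induction to both. If either gives (i), add a
cycle from the other. If either gives (iii), we are done. If both give (ii), then
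the union of $X$ and the two sets obtained satisfies (ii).
\end{proof}

Next we uncross walks. The underlying idea is the known derivation of Pym's
linkage theorem~\cite{Pym} from stable matchings. Let $\cL$ be a family of walks
in $G$. A \emph{contact} is a walk joining a specified position on one member to
a specified position on another. Its \emph{splice} follows the first member from
its start to the contact, then the contact, and then the second member back to
its start. The two initial subwalks are the \emph{arms} of the splice. Contacts
are \emph{independent} if no two involve a common member.

\begin{lemma}\label{lem:splice}
Suppose that every ball of radius $6\rho$ meets at most eight members of $\cL$.
Let $\mathcal C$ be a set of contacts of length at most $2\rho$ which contains
$p$ independent contacts. Then $\mathcal C$ contains at least $p/200$ independent
contacts whose splices have the following properties.
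\begin{enumerate}[label=\textup{(\alph*)}]
\item A ball of radius $\rho$ that meets the contact of one splice meets no other
splice.
\item No contact in $\mathcal C$ joins positions on the arms of two different
splices.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\mathcal C$ as a multigraph on $\cL$. Each member orders its contacts by
their positions on it, earliest first, breaking ties arbitrarily. Take weights
from Theorem~\ref{thm:stable}, and call a member \emph{saturated} if the weights
at it sum to $1$. The \emph{tip} of a saturated member is the position of its
last contact of positive weight. The tip of any other member is its last
position. Every contact meets some saturated member at or after its tip, while a
contact of positive weight meets both its members at or before their tips.

There are at least $p$ saturated members, so the total weight is at least $p/2$.
Hence a maximal independent set of contacts of positive weight has size at least
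$p/4$. For each contact $e$ in such a set, mark one of its ends and the tips of
its two members. Draw an arc from $e$ to another contact $e'$ of the set if a
member of $e'$ is within distance $6\rho$ of a vertex marked for $e$. All
out-degrees are at most $24$. So we can keep a $1/49$ fraction of these contacts
with no arc between them.

If a ball of radius $\rho$ meets $e$ and the splice of $e'$, then a member of
$e'$ is within distance $6\rho$ of the marked end of $e$. This proves (a). A
contact between two arms must meet one of them at the tip of its member, and this
tip is marked. This proves (b).
\end{proof}

Let $\tG$ be the bipartite double cover of $G$. Its vertex set is
$V(G)\times\{0,1\}$, and $(u,i)$ is adjacent to $(v,1-i)$ whenever $uv\in E(G)$.
The \emph{mirror} of $(v,i)$ is $(v,1-i)$. The preimage of $B(v,\rho)$ under the
projection to $G$ is the union of the balls of radius $\rho$ around $(v,0)$ and
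$(v,1)$. So if a family is $\rho$-half-integral in $\tG$, then every ball of
radius $\rho$ in $G$ meets at most four of the projections.

\begin{lemma}\label{lem:join}
Let $(P_i)_{i\in[p]}$ and $(Q_i)_{i\in[p]}$ be two $6\rho$-half-integral families
of walks in $\tG$, where $P_i$ and $Q_i$ have the same last vertex. Then $\tG$
has a $\rho$-half-integral family of at least $p/200$ walks, each going from the
start of some $P_i$ to the start of some $Q_j$ within distance $2\rho$ of
$P_i\cup Q_j$. No $P_i$ or $Q_j$ is used twice.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:splice} to the projections of all $2p$ walks. The contacts
are the projections of the walks of length at most $2\rho$ in $\tG$ from some
$P_i$ to some $Q_j$. The splices lift to walks of the required form. Suppose that
a ball of radius $\rho$ in $\tG$ meets three of them. By (a), it meets an arm of
each. These arms cannot all come from the same family. So two of them are joined
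by a contact, contrary to (b).
\end{proof}

\begin{lemma}\label{lem:project}
Let $A\subseteq V(\tG)$, and let $\cL$ be a $6\rho$-half-integral family of $p$
walks in $\tG$ from $A$ to the mirror of $A$. Then $G$ has a $\rho$-half-integral
family of at least $p/800$ walks, each of which lifts to a walk from $A$ to the
mirror of $A$. Each uses one or two members of $\cL$, in the sense that it lies
within distance $2\rho$ of their projections and its ends are ends of these
projections. No member is used twice.
\end{lemma}

\begin{proof}
Consider the projections of the members. The contacts are now the projections of
the walks of length at most $2\rho$ from one member to the mirror of another.
Suppose that $B(v,\rho)$ contains a position on each of three projections. The
corresponding vertices of $\tG$ are within distance $\rho$ of $(v,0)$ or $(v,1)$,
and not all of the same one. So two of these positions are joined by a contact.

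If there are fewer than $p/4$ independent contacts, then at least $p/2$ members
have no contact between them. Their projections are as required. Otherwise the
splices given by Lemma~\ref{lem:splice} are as required, by (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $p=800\cdot200^2k$, and let $N$ and $c$ be given by
Proposition~\ref{prop:menger} for $3p$ paths. Put $R=400cr$ and $t=8p+4N+2$. Let
$\theta$ and $c'$ be given by Proposition~\ref{prop:bramble} for $kt$ subgraphs
and $n=N$. By Lemma~\ref{lem:oddhaven}, we may assume that $G$ has a
$(\theta,c'R)$-haven $\beta$ such that no $G[\beta(X)]$ is bipartite. We find $k$
odd cycles.

Proposition~\ref{prop:bramble} gives an $R$-half-integral family of $kt$ pairwise
intersecting connected $(N,R)$-large subgraphs. Split it into $k$ groups of size
$t$. If the union of each group contains an odd cycle, we are done. So let
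$F_1,\dots,F_t$ be a group whose union $F$ has a proper colouring
$\chi\colon V(F)\to\{0,1\}$. Let $F^0$ be the copy of $F$ in $\tG$ on the
vertices $(x,\chi(x))$, and let $F^1$ be its mirror. Define $F_a^0$ and $F_a^1$
likewise. The projection of a walk from $F^0$ to $F^1$, closed up by any path in
$F$, is a closed walk of odd length.

\step{Paths that break the parity}
Choose a vertex $x_a$ in each $F_a$. Let
\[
A=\{(x_a,\chi(x_a)):a\le t/2\},\qquad Z=\{(x_a,1-\chi(x_a)):a>t/2\}.
\]
Let $X$ be the projection of at most $N$ vertices of $\tG$. At most $2N<t/2$ of
the $F_a$ meet $B(X,R)$. The others lie in $\beta_R(X)$, because they are
connected and large. As $G[\beta_R(X)]$ is connected and not bipartite, it has
walks of both parities between any two of its vertices. Hence $V(\tG)$ is
$(N,R)$-robust in $\tG$.

Proposition~\ref{prop:menger} gives a $400r$-half-integral family of $3p$
$(A,Z)$-paths in $\tG$. Each shares an end with at most two others, so we can
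choose $L_1,\dots,L_p$ among them of which no two share an end.

\step{Freeing some of the subgraphs}
Choose subpaths $I_i\subseteq L_i$ and $2p$ distinct indices $a_i,b_i$ such that
one end of $I_i$ is within distance $100r$ of $F^0_{a_i}$ and the other is within
distance $100r$ of $F^1_{b_i}$. This is possible with $I_i=L_i$. Make the choice
so that the total length of the $I_i$ is least.

Let $a$ be an index that was not chosen. No internal vertex of any $I_i$ is
within distance $100r$ of $F_a^0$ or $F^1_a$, since otherwise we could shorten
$I_i$ and replace $a_i$ or $b_i$ by $a$. The projection of each of the $2p$ ends
is within distance $100r$ of at most two of the $F_a$. So at least $t-6p\ge2p$ of
the $F_a$ are at distance more than $100r$ from the projections of all the $I_i$.
Call these subgraphs \emph{free}, and assign distinct free subgraphs to the $2p$
chosen indices.

Let $J_i$ be a walk which starts at a vertex of $F^0_{a_i}$ projecting into the
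free subgraph assigned to $a_i$, runs inside $F^0_{a_i}$, and then takes at most
$100r$ further steps to the corresponding end of $I_i$. Define $J'_i$ in the same
way from $F^1_{b_i}$ and the other end of $I_i$. As $R\ge400r$, each of the
families $(J_i)$ and $(J'_i)$ is $216r$-half-integral.

\step{Uncrossing}
Apply Lemma~\ref{lem:join} with $\rho=36r$ to $(J_i)$ and $(I_i)$. We obtain at
least $p/200$ walks, ending at the last vertices of distinct members $J'_j$.
Apply Lemma~\ref{lem:join} with $\rho=6r$ to these walks and the corresponding
$J'_j$. We obtain a $6r$-half-integral family of at least $800k$ walks from $F^0$
to $F^1$. Finally, Lemma~\ref{lem:project} with $\rho=r$ gives an
$r$-half-integral family of walks $W_1,\dots,W_k$ in $G$, each of which lifts to
a walk from $F^0$ to $F^1$.

If $J_i$ was used to build $W_h$, say that $W_h$ \emph{owns} $F_{a_i}$ and the
free subgraph assigned to $a_i$. Do the same for $J'_i$ and $b_i$. No subgraph
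has two owners. The ends of $W_h$ lie in two free subgraphs that it owns. These
are connected and intersect, so together with $W_h$ they contain an odd cycle
$C_h$. The three applications moved us by at most $72r+12r+2r=86r$. So every
vertex of $W_h$ is within distance $86r$ of the projection of some $I_i$, or
within distance $186r$ of a subgraph owned by $W_h$.

Consider a ball $B(v,r)$. If it meets no free subgraph, then it can meet $C_h$
only in $W_h$, so it meets at most two of the cycles. If it meets a free
subgraph, then it is at distance more than $86r$ from the projection of every
$I_i$. In that case, whenever it meets $C_h$, the ball $B(v,187r)$ meets a
subgraph owned by $W_h$. As $187r\le R$, this happens for at most two values of
$h$. Thus $C_1,\dots,C_k$ is an $r$-half-integral family.
\end{proof}

\section{Discussion}\label{sec:discussion}

Our functions grow very quickly, and we have not tried to optimise them. For
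ordinary cycles, $\mathcal O(k\log k)$ balls of radius $\mathcal O(r)$
suffice~\cite{CDJKMMS}, as conjectured in~\cite{AGHK}. Our radii are linear in
$r$ but depend on $k$ or $t$.

\begin{question}
Do Theorems~\ref{thm:odd} and~\ref{thm:grid} hold with polynomially many balls of
radius $Cr$, for an absolute constant $C$?
\end{question}

Liu~\cite{LiuHalf} proved that the minor models of every graph, planar or not,
have the half-integral Erd\H{o}s-P\'osa property. We expect this to hold at every
scale.

\begin{conjecture}
For every graph $H$ there is a function $f$ such that for all positive integers
$k$ and $r$, every graph $G$ has either an $r$-half-integral family of $k$
subgraphs, each with an $H$ minor, or a set $X$ of at most $f(k)$ vertices such
that $G-B_G(X,f(k)r)$ has no $H$ minor.
\end{conjecture}

Our proof uses the fact that every odd closed walk contains an odd cycle, so a
member of the family may cross itself. A minor model may not. The conjecture
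seems to require a version of Lemma~\ref{lem:spare} that spares a linkage with a
prescribed pattern in place of a single path.

\end{document}
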